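\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\theoremstyle{definition}
\newtheorem{Theoremx}{Theorem}
\renewcommand{\theTheoremx}{\Alph{Theoremx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{xmp}[thm]{Example}
\newtheorem{qst}[thm]{Question}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*)}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Fl}{\mathrm{Fl}}

\title[Lim and small Cohen--Macaulay modules]{Lim and small Cohen--Macaulay modules for isolated singularities in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

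\begin{document}

\begin{abstract}
We study how small the difference $\ell_R(M/\fq M)-e(\fq,M)$ can be for finitely generated modules $M$ over a complete local domain $R$ of mixed characteristic. If $R[1/p]$ is regular and the residue field is perfect, we show that $R$ has a lim Cohen--Macaulay sequence, so the difference can be made negligible compared to the rank. It cannot always be made zero: for every $p$ and every dimension $d\geq 3$ we construct a normal isolated singularity of mixed characteristic with no small Cohen--Macaulay module. In particular, Hochster's conjecture fails for three-dimensional rings of mixed characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Comparing colength with multiplicity is one of the oldest ways to measure the failure of the Cohen--Macaulay property. Let $R$ be a complete local domain of dimension $d$, let $\fq$ be a parameter ideal, and let $M$ be a finitely generated module of dimension $d$. The quantity
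\begin{equation}\label{defect}
\ell_R(M/\fq M)-e(\fq,M)
\end{equation}
is nonnegative. It is independent of $\fq$ when $M$ is Buchsbaum, and it vanishes exactly when $M$ has depth $d$, in which case $M$ is called a \emph{small Cohen--Macaulay module}. Hochster conjectured that such a module always exists \cite{Hoc73}. For $d\leq 2$ the normalization of $R$ is one.

In prime characteristic, Frobenius gives strong control of \eqref{defect}. The Buchsbaum theory for Frobenius closure of Goel, Maddox, Miller, Quy and Simpson \cite{GMMQS}, which follows that of Ma and Quy for tight closure \cite{MQ22}, uses this quantity for the modules $F^e_*R$ and $F^e_*R/R$. If $R$ is Buchsbaum with perfect residue field, its value on $F^e_*R$ does not depend on $e$, while the rank is $p^{ed}$. A version of this holds for all $F$-finite rings (see Section~\ref{sec:prelim} for the terminology).

\begin{thm}[{\cite[Theorem 5.4]{BHM}}]\label{thm:BHM}
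If $R$ is an $F$-finite local ring of characteristic $p>0$, then the modules $F^e_*R$ form a lim Cohen--Macaulay sequence.
\end{thm}

Bhatt, Hochster and Ma conjectured that every complete local domain with algebraically closed residue field has a lim Cohen--Macaulay sequence. Both conjectures have recently been disproved in equal characteristic zero. Anghel excluded graded small Cohen--Macaulay modules over certain cones \cite{Ang26}, Chen \cite{Che26} and OpenAI \cite{OAI26} treated arbitrary modules over completed cones, and Anghel and Chindea excluded lim Cohen--Macaulay sequences \cite{AC26}.

Less is known in mixed characteristic. The counterexamples of \cite{AC26} in this setting have dimension at least four and a singular locus of positive dimension. To our knowledge both conjectures have remained open in dimension three and for isolated singularities. Lim Cohen--Macaulay sequences are known to exist for rings which carry a perfectoid tower or a suitable lift of Frobenius \cite{IS}. Small Cohen--Macaulay \emph{algebras} need not exist \cite{Bha14,ST}, but this does not exclude modules.

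We settle both conjectures for isolated singularities of mixed characteristic, and the answers are opposite.

\begin{Theoremx}\label{thm:A}
Let $R$ be a complete local domain of mixed characteristic $(0,p)$ with perfect residue field.
\begin{enumerate}
\item If $R[1/p]$ is regular, for instance if $R$ has an isolated singularity, then $R$ has a lim Cohen--Macaulay sequence consisting of module-finite $R$-algebras.
\item If $R[1/p]$ is locally a complete intersection, then $R$ has a weakly lim Cohen--Macaulay sequence.
\end{enumerate}
\end{Theoremx}

\begin{Theoremx}\label{thm:B}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let $d\geq 3$. There is a $d$-dimensional complete normal local domain of mixed characteristic, with residue field $k$ and an isolated singularity, which has no small Cohen--Macaulay module.
\end{Theoremx}

Thus the infimum of $\ell_R(M/\fq M)/e(\fq,M)$ is $1$ for the rings of Theorem~\ref{thm:A}, and it need not be attained. By \cite[Theorem 3.1]{HS26}, Theorem~\ref{thm:A} also proves the Q-sequence conjecture for these rings.

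Theorem~\ref{thm:A} rests on a structure theorem which brings every ring with regular generic fiber within reach of almost purity.

\begin{Theoremx}\label{thm:C}
Let $R$ be a $d$-dimensional complete local domain of mixed characteristic with perfect residue field $k$, and suppose that $R[1/p]$ is regular. There are a module-finite extension domain $R'$ of $R$ and a module-finite inclusion $W(k)[[x_2,\dots,x_d]]\subseteq R'$ which is \'etale after inverting $p$.
\end{Theoremx}

In view of Theorem~\ref{thm:A}, no lower bound for \eqref{defect} proportional to the rank can prove Theorem~\ref{thm:B}. We use infinite descent instead. We write down a finite system of equations such that any solution by operators on a suitable module of finite length induces a solution on a proper quotient. The idea of a system that simulates itself is borrowed from fixed-point tilings \cite{DRS12}. The obstruction depends only on an Artinian quotient of the ring, which allows us to realize it in mixed characteristic.

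Section~\ref{sec:prelim} collects background. Theorems~\ref{thm:C} and~\ref{thm:A} are proved in Section~\ref{sec:lim}, and Theorem~\ref{thm:B} in Section~\ref{sec:small}. These two sections are independent, as is their notation. Section~\ref{sec:examples} contains examples, including an $F$-Buchsbaum domain with no small Cohen--Macaulay module.

\section{Preliminaries}\label{sec:prelim}

Local rings are Noetherian. We write $\ell(-)$ for length, $\nu(-)$ for the minimal number of generators, and $W=W(k)$ for the Witt vectors of a perfect field $k$. Powers of tuples are taken entrywise.

\subsection{Lim Cohen--Macaulay sequences}
Let $R$ be local of dimension $d$. A sequence of finitely generated $d$-dimensional modules $M_n$ is \emph{lim Cohen--Macaulay} if the Koszul homology satisfies $\ell(H_i(\underline x;M_n))=o(\nu(M_n))$ for all $i\geq1$. It is \emph{weakly lim Cohen--Macaulay} if $\ell(M_n/\underline xM_n)-e(\underline x,M_n)=o(\nu(M_n))$. Neither condition depends on the system of parameters $\underline x$; see \cite{BHM} and \cite[Section 2]{HS26}.

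\subsection{Tilting and approximation}
Let $K$ be the completion of $W[1/p](p^{1/p^\infty})$, and let $t\in K^\flat$ correspond to the chosen roots of $p$. A superscript $\circ$ denotes power-bounded elements.

\begin{thm}\label{thm:tilt}
\begin{enumerate}
\item \cite[Theorems 5.2 and 7.9]{Sch12} Let $\mathcal S$ be a finite \'etale algebra over a perfectoid $K$-algebra $\mathcal A$. Then $\mathcal S$ is perfectoid, $\mathcal S^\flat$ is finite \'etale over $\mathcal A^\flat$, and $\mathcal S^\circ/p\cong\mathcal S^{\flat\circ}/t$ as algebras over $\mathcal A^\circ/p\cong\mathcal A^{\flat\circ}/t$.
\item \cite[Proposition 5.4.53]{GR03} If a ring $E$ is henselian along a nonzerodivisor $t$, with $t$-adic completion $\widehat E$, then base change is an equivalence between finite \'etale algebras over $E[1/t]$ and over $\widehat E[1/t]$.
\end{enumerate}
\end{thm}

The next lemma is a form of Elkik's approximation theorem \cite{Elk73}. We include a proof because the bound must be independent of the target.

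\begin{lem}\label{lem:newton}
Let $R$ be a complete local domain of mixed characteristic with perfect residue field $k$ and with $R[1/p]$ regular. There is an integer $N_0$ with the following property. If $R'$ is a $p$-torsion-free complete local $W$-algebra and $N\geq N_0$, then every local $W$-algebra map $R\to R'/p^NR'$ agrees modulo $p$ with a $W$-algebra map $R\to R'$.
\end{lem}

\begin{proof}
Write $R=W[[X_1,\dots,X_m]]/I$ and let $\delta\colon I/I^2\to R^m$ be the Jacobian map. The residue fields of $W[[X]][1/p]$ at maximal ideals are finite separable extensions of $W[1/p]$. The Jacobian criterion therefore shows that $\delta[1/p]$ is split injective. Choose $\psi\colon R^m\to I/I^2$ and $c$ with $\psi\delta=p^c$, and set $N_0=2c+1$.

Suppose $a\in\fm_{R'}^{\oplus m}$ satisfies $I(a)\subseteq p^NR'$. Evaluation at $a$ gives $\mathrm{ev}\colon I/I^2\to p^NR'/p^{2N}R'$. Choose $b_j\in p^{N-c}R'$ with $p^cb_j\equiv-\mathrm{ev}\,\psi(e_j)$. For $f\in I$,
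\[
p^c\Big(f(a)+\sum_j\partial_jf(a)b_j\Big)\equiv\mathrm{ev}(p^cf-\psi\delta f)=0\pmod{p^{2N}}.
\]
Hence $I(a+b)\subseteq p^{2N-2c}R'$. Since $2N-2c>N$, iteration converges to a zero of $I$ congruent to $a$ modulo $p$.
\end{proof}

\subsection{Free modules over truncated polynomial rings}

\begin{lem}\label{lem:free}
Let $Q\geq2$.
\begin{enumerate}
\item Let $z_1,\dots,z_d$ be a regular sequence on a module $M$, and suppose $p\in(z^Q)=(z_1^Q,\dots,z_d^Q)$. Then $M/(z^Q)M$ is free over $\Fp[Z]/(Z^Q)$, where $Z_i$ acts as $z_i$.
\item A module $V$ over $\Fp[t_1,\dots,t_d]/(t^{Q^2})$ which is free over the subring generated by $t_1^Q,\dots,t_d^Q$ is free.
\end{enumerate}
\end{lem}

\begin{proof}
A module over an Artinian local ring is free if its first Tor with the residue field vanishes.

(a) A relation $\sum z_i\overline m_i=0$ lifts to a relation $\sum z_i(m_i-z_i^{Q-1}m_i')=0$ in $M$, and this is a Koszul boundary. So every relation is induced by relations among the $Z_i$ in $\Fp[Z]/(Z^Q)$, which is the required vanishing.

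(b) Let $C_1,C_2$ be finite local $\Fp$-algebras with residue field $\Fp$. By the local flatness criterion, $V$ is free over $C_1\otimes C_2$ if and only if it is free over $C_2$ and $V/\fm_{C_2}V$ is free over $C_1$. Adjoining the $t_i$ one at a time, we may thus assume $d=1$. Put $z=t^Q$ and suppose $tv=0$. Then $zv=0$, so $v=z^{Q-1}v'$. From $z^{Q-1}tv'=0$ we get $tv'=zv''$, and hence $v=t^{Q^2-1}v''$. Again the first Tor vanishes.
\end{proof}

\section{\'Etale covers and lim Cohen--Macaulay sequences}\label{sec:lim}

Throughout this section $R$ is a $d$-dimensional complete local domain of mixed characteristic with perfect residue field $k$. We fix a module-finite inclusion $A=W[[x_2,\dots,x_d]]\subseteq R$.

\subsection{Covers with trivial cotangent class}
Recall that a ring map is \emph{syntomic} if it is flat and finitely presented with local complete intersection fibers. Its cotangent complex $\mathbb L$ is then perfect.

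\begin{lem}\label{lem:K}
Let $C$ be a Noetherian $\mathbb Q$-algebra and let $\kappa\in K_0(C)$ have rank zero. There is a finite faithfully flat syntomic map $C\to C_1$ such that $[\mathbb L_{C_1/C}]$ is the image of $\kappa$ in $K_0(C_1)$.
\end{lem}

\begin{proof}
Write $\kappa=[E]-a$, where $E$ is a direct summand of $C^n$ of rank $a$. Let $\Fl$ be the variety of complete flags in $\mathbb Q^n$, with tautological line bundles $L_1,\dots,L_n$. Let $Y\subseteq\Fl\times\Spec C$ parametrize the flags whose $a$th member is $E$. It is smooth and projective over $C$, and the classes of $E$ and $\Omega_{Y/C}$ on $Y$ come from $K_0(\Fl)$.

On a projective scheme over an affine Noetherian base, every high power of a very ample bundle has a section whose zero locus contains no positive-dimensional component of a fiber \cite[Theorem 5.1]{GLL15}. Apply this repeatedly to $Y$, with a very ample bundle from $\Fl$. We obtain a subscheme $\Spec C_0$, cut out by a fiberwise regular sequence, which is finite, faithfully flat and syntomic over $C$. The class $\kappa-[\mathbb L_{C_0/C}]$ comes from a class of rank zero in $K_0(\Fl)$.

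For a line bundle $L$ and $m\geq1$, the algebra $\operatorname{Sym}(L)/(L^m)$ is finite, faithfully flat and syntomic, with cotangent class $L-L^m$. These classes add under tensor products of algebras. It therefore suffices to show that the additive monoid $\Sigma\subseteq K_0(\Fl)$ generated by all $L-L^m$ contains every class of rank zero.The group $K_0(\Fl)$ is spanned by line bundles. These are the Laurent monomials in the $L_i$, and every symmetric Laurent polynomial in the $L_i$ equals its rank. So the sum of the conjugates of $L-L^m$ under the symmetric group is zero, and $\Sigma$ is a group. For $N\gg0$ we have $(1-L)^N=0$, whence
\[
\sum_{m=0}^N(-1)^m\binom Nm(L-L^m)=0.
\]
The term $m=0$ shows that $L-1\in\Sigma$, as required.
\end{proof}

\begin{lem}\label{lem:ci}
Suppose $R[1/p]$ is locally a complete intersection. There are $f_1,\dots,f_n\in A[u_1,\dots,u_n]$ and an $A$-algebra map $R\to C_1:=A[1/p][u]/(f)$ such that $C_1\neq0$, each $u_j\in C_1$ is integral over $A$, and the image of $A[u]$ in $C_1$ contains that of $R$.
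\end{lem}

\begin{proof}
The ring $C=R[1/p]$ is finite and syntomic over $A[1/p]$. Lemma~\ref{lem:K} with $\kappa=-[\mathbb L_{C/A[1/p]}]$ gives $C_1$ with $[\mathbb L_{C_1/A[1/p]}]=0$. Write $C_1=A[1/p][u]/I$, where the $u_j$ are integral over $A$ and include generators of $R$. Then $I/I^2$ is stably free, of rank equal to the number of variables. After adding variables which map to zero, it is free. Lift a basis to $f\subseteq I$. By Nakayama's lemma there is $g\in1+I$ with $gI\subseteq(f)$. Adding one more variable $u'$ and the equation $gu'-1$ gives the presentation.
\end{proof}

We now perturb these equations so that a linear term dominates their derivatives. This device is modeled on the constructions of \'etale covers by Kedlaya \cite{Ked05} and Achinger \cite{Ach17}.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take $f$ as in Lemma~\ref{lem:ci}, and let $I_1$ be the kernel of $A[u]\to C_1$. Choose $c$ with $p^cI_1\subseteq(f)$, and choose monic polynomials $h_j$ over $A$ with $h_j(u_j)\in I_1$. Fix $N>c+N_0$, with $N_0$ as in Lemma~\ref{lem:newton}, and put $q=p^{N+2}$.

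Adjoin $q$th roots of the $u_j$ to a residue field of $C_1$. This gives a surjection from $A[v_1,\dots,v_n]$ onto a domain $\overline C$ of characteristic zero in which $f(v^q)=0$. It is finite over $A$, hence complete and local. Let $B$ be the completion of $A[v]$ at the preimage of $\fm_{\overline C}$, a regular local ring of dimension $d+n$. The elements
\[
F_i=f_i(v^q)+p^Nsv_i\in B[[s]]\qquad(1\leq i\leq n)
\]
lie in the kernel of the map $B[[s]]\to\overline C$ sending $s$ to $0$. Let $\mathfrak P$ be a minimal prime of $(F)$ inside this kernel, and put $D=B[[s]]/\mathfrak P$.

The domain $D$ has characteristic zero and dimension at least $d+1$. In $D$ we have $h_j(v_j^q)\in p^{N-c}D$, so $D$ is finite over $A[[s]]$ and is generated as an algebra by the $v_j$. Comparing dimensions gives $A[[s]]\subseteq D$. Let $R'$ be the quotient of $D$ by a prime lying over $(s-p)$. It is a finite extension domain of $A$ in which
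\[
f_i(v^q)=-p^{N+1}v_i.
\]
Differentiating shows that $p^{N+1}(1+pX)\,dv=0$ for some matrix $X$ over $R'$. Thus $p^{N+1}\Omega_{R'/A}=0$. A finite unramified extension domain of a normal Noetherian domain is \'etale, so $R'[1/p]$ is \'etale over $A[1/p]$.

The substitution $u\mapsto v^q$ sends $I_1$ into $p^{N-c}R'$, and so gives an $A$-algebra map $R\to R'/p^{N-c}R'$. By Lemma~\ref{lem:newton} it agrees modulo $p$ with a $W$-algebra map $\phi\colon R\to R'$. This map need not be $A$-linear, but
\begin{equation}\label{eq:sop}
\phi(x_i)\equiv x_i\pmod{pR'}.
\end{equation}
Hence $R'$ is finite over $R$. Since both are domains of dimension $d$, the map $\phi$ is injective.
\end{proof}

\subsection{Comparison with Frobenius}
Put $A^\flat=k[[t,x_2,\dots,x_d]]$ and
\[
A_n=A[p^{1/p^n},x_2^{1/p^n},\dots,x_d^{1/p^n}],\qquad A^\flat_n=(A^\flat)^{1/p^n},
\]
so that $A_n/p=A_n^\flat/t$. The subscript $\infty$ denotes the union over $n$. The following statement is in the spirit of Andreatta's rings of norms \cite{And06}; we deduce the form we need from Theorem~\ref{thm:tilt}.

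\begin{prp}\label{prp:norms}
Let $R'$ be a finite extension domain of $A$ which is \'etale after inverting $p$, and let $S_n$ be the integral closure of $A_n$ in $(R'\otimes_AA_n)[1/p]$. There is a normal, finite, torsion-free $A^\flat$-algebra $T$ such that
\[
S_n/p^{1/p}S_n\cong T^{1/p^n}/t^{1/p}T^{1/p^n}
\]
as $A_n$-algebras for all $n\gg0$.
\end{prp}

\begin{proof}
For some $c$, the diagonal idempotent of $R'[1/p]$ over $A[1/p]$ has the form $p^{-c}\sum a_i\otimes b_i$ with $a_i,b_i\in S_0$. Then $p^cs=\sum\operatorname{Tr}(sa_i)b_i$ for $s\in S_n$, so
\begin{equation}\label{eq:sandwich}
p^cS_n\subseteq S_0A_n\qquad(n\leq\infty).
\end{equation}
It follows that $\widehat S_\infty[1/p]=R'\otimes_A\widehat A_\infty[1/p]$, where the completions are $p$-adic. This is a finite \'etale algebra over the perfectoid algebra $\widehat A_\infty[1/p]$, whose tilt is $\widehat{A^\flat_\infty}[1/t]$. Its ring of power-bounded elements is $\widehat S_\infty$. Indeed, modulo $\widehat S_\infty$ any element lies in some $S_n[1/p]$, and $S_n$ is Noetherian and normal.

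By Theorem~\ref{thm:tilt} and the invariance of \'etale covers under perfection, the tilt of $\widehat S_\infty[1/p]$ descends to a finite \'etale $A^\flat[1/t]$-algebra. Let $T$ be the integral closure of $A^\flat$ in that algebra. The integral closure of $A_n^\flat$ in its base change is $T_n:=T^{1/p^n}$. The preceding paragraph applies to the rings $T_n$ as well, so we may identify
\[
E:=S_\infty/p=T_\infty/t.
\]
We use bars for images in $E$, and we put $\epsilon=1/p$.

Taking $p^j$th roots in the analogue of \eqref{eq:sandwich} for $T$, we find $j\geq1$ with $t^\epsilon T_n\subseteq T_jA_n^\flat$ for $j\leq n\leq\infty$. Choose $m\geq j$ with $\overline T_j\subseteq\overline S_m$. Then
\begin{equation}\label{eq:one}
p^\epsilon\overline T_n\subseteq\overline S_n\qquad(n\geq m),
\end{equation}
and also $p^\epsilon S_\infty\subseteq S_mA_\infty+pS_\infty$. Iterating the last containment and using \eqref{eq:sandwich} gives $p^\epsilon S_\infty\subseteq S_mA_\infty$. For $n\geq m$, an $A_n$-linear retraction $A_\infty\to A_n$ induces an $S_n$-linear retraction $S_\infty[1/p]\to S_n[1/p]$. Applying it gives $p^\epsilon S_n\subseteq S_mA_n$. Since $\overline S_m\subseteq\overline T_n$ for large $n$, we get
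\begin{equation}\label{eq:two}
p^\epsilon\overline S_n\subseteq\overline T_n\qquad(n\gg0).
\end{equation}

By normality, $p^\epsilon S_\infty\cap S_n=p^\epsilon S_n$ and $t^\epsilon T_\infty\cap T_n=t^\epsilon T_n$. We may therefore divide \eqref{eq:one} and \eqref{eq:two} by $p^\epsilon$, and conclude that $S_n$ and $T_n$ have the same image in $E/p^{1-\epsilon}$. As $\epsilon\leq1-\epsilon$, they have the same image in $E/p^\epsilon$. These images are $S_n/p^\epsilon$ and $T_n/t^\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
(a) Let $R'$ be the ring constructed for Theorem~\ref{thm:C}, and take $S_n$ and $T$ as in Proposition~\ref{prp:norms}. Each $S_n$ is a finite $R$-algebra through $\phi$, and its rank is a fixed positive multiple of $p^{nd}$. Write $x=x_2,\dots,x_d$. By \eqref{eq:sop}, the Koszul homology of $S_n$ on $p,x$ is the same for the $R$-module and $A$-module structures.

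The module $S_n/p$ has a filtration with $p$ factors isomorphic to $S_n/p^{1/p}$. For $i\geq1$ and $n\gg0$ we obtain
\[
\ell\big(H_i(p,x;S_n)\big)\leq p\,\ell\big(H_i(x;S_n/p^{1/p})\big)=p\,\ell\big(H_i(t^{1/p},x;T^{1/p^n})\big).
\]
The ring $T^{1/p}$ is a finite product of $d$-dimensional complete local domains with perfect residue fields. By Theorem~\ref{thm:BHM}, the right side is $o(p^{nd})$.

(b) Take $f$ as in Lemma~\ref{lem:ci}. Repeat the construction of $D$ in the proof of Theorem~\ref{thm:C} with $q=1$ and $N>c$, using the equations $f_i(u)+p^Ns_i$ in $B[[s_1,\dots,s_n]]$. The result is a finite extension domain $D$ of $A[[s]]=A[[s_1,\dots,s_n]]$. The derivations $\partial/\partial s_i$ show that $D[1/p]$ is regular. By (a) there are finitely generated $D$-modules $M_j$ with
\[
\nu_{A[[s]]}(M_j)/\rank_{A[[s]]}M_j\longrightarrow1.
\]
Let $\overline M_j$ be $M_j/(s)M_j$ modulo its $p$-power torsion. It is killed by $I_1$, so it is an $R$-module, compatibly with its $A$-module structure. In passing to $\overline M_j$ the number of generators cannot increase and the rank cannot decrease. Hence $\nu_A(\overline M_j)/\rank_A\overline M_j\to1$. These two numbers are the colength and the multiplicity of $(p,x)$ on $\overline M_j$, and the first is at most $\ell(R/(p,x))\,\nu_R(\overline M_j)$. So the sequence is weakly lim Cohen--Macaulay.
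\end{proof}

\section{Rings without small Cohen--Macaulay modules}\label{sec:small}

Fix $p$ and $d\geq3$. Let $P=\Fp[Z_1,\dots,Z_d]$, with graded pieces $P_j$. Put $\fn=(Z_1,\dots,Z_d)$ and $\fn^{[m]}=(Z_1^m,\dots,Z_d^m)$.

\subsection{Expressing a linear condition by one equation}
The hypothesis $d\geq3$ is essential in the next lemma. The phenomenon behind it, that ideals with few generators can have arbitrarily complicated resolutions, is well known \cite{Bru76}.

\begin{lem}\label{lem:embed}
Let $N\subseteq P^4$ be a submodule containing $\fn^{[m]}P^4$. There are $g_1,\dots,g_4\in\fn$ and forms $g_5,\dots,g_{d+5}$ generating an $\fn$-primary ideal $J$ such that the map $(u_i)\mapsto\sum_{i\leq4}g_iu_i$ carries $N$ into $\fn J$ and induces an injection $P^4/N\to P/J$.
\end{lem}

\begin{proof}
The ring $P/\fn^{[m]}$ is Artinian Gorenstein, so $P^4/N$ embeds in $(P/\fn^{[m]})^s$ for some $s\geq3$. Suppose we have an $\fn$-primary ideal $J_0$, generated by $d+1$ forms of degree at most $s+1$, such that $P/J_0$ has $s$ independent socle elements of degree $2s-1$. Base change along the flat map $Z_i\mapsto Z_i^m$ then gives an ideal $J$ and an embedding $(P/\fn^{[m]})^s\to P/J$. The composite embedding of $P^4/N$ is given by elements $g_1,\dots,g_4\in\fn^{m(2s-1)}$, and $J\cap\fn^{m(2s-1)}\subseteq\fn J$ because $2s-1>s+1$. So it suffices to construct $J_0$.

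Put $y=Z_2$ and $v=Z_1Z_3$. Define $h_{-1}=0$, $h_0=1$ and $h_{j+1}=yh_j-vh_{j-1}$, and let
\[
J_0=(h_s,\ h_{s+1},\ Z_1^{s+1},\ Z_3^{s+1},\ Z_4,\dots,Z_d).
\]
In $E=\Fp[y,v]/(h_s,h_{s+1})$ the recursion gives $v^jh_{s-j}=0$ for $0\leq j\leq s$. Since $h_j\equiv y^j$ modulo $v$, the space $v^jE/v^{j+1}E$ is spanned by the $v^jy^i$ with $i<s-j$. With $\deg y=1$ and $\deg v=2$, the ring $E$ is a graded complete intersection of length $s(s+1)/2$. So these spanning sets are bases, and $v^jh_{s-1-j}\notin v^{j+1}E$.

The forms
\[
\sigma_j=Z_1^{s-j}v^jh_{s-1-j}\qquad(0\leq j<s)
\]
have degree $2s-1$. In $P/J_0$ they are killed by $Z_1$ because $Z_1^{s+1}=0$, and by $Z_3$ because $v^{j+1}h_{s-1-j}=0$. They are killed by $y$ because $yh_{s-1-j}=h_{s-j}+vh_{s-2-j}$. Give $Z_1$ weight $1$, $Z_3$ weight $-1$, and the other variables weight $0$. The part of $P/J_0$ of weight $s-j$ is $Z_1^{s-j}\cdot E/v^{j+1}E$. Thus the $\sigma_j$ are nonzero and have distinct weights.
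\end{proof}

\subsection{A system of equations which reproduces itself}
We define rings $B$ and $\Lambda$ in three stages. The order matters: $B$ depends only on $p$ and $d$, and has variables reserved for the values of a polynomial map $G$ which is chosen afterwards.

\smallskip
\emph{The ring $B$.} Take the following tuples of variables:
\begin{itemize}
\item $z$ and $t$, of length $d$, and $u$, of length $d+5$;
\item $a_j$ and $\alpha_j$ for $j=1,2,3$, of length $d+1$;
\item $b_j$ and $\beta_j$ for $j=1,2,3$, and $H_{12},H_{13},H_{23}$, of length $2d+5$.
\end{itemize}
Write $b_j=(b_j',b_j'')$, with parts of lengths $d+5$ and $d$. Let $w_1,\dots,w_r$ list the entries of all the $a_j,b_j$, and let $\omega_1,\dots,\omega_r$ be the corresponding entries of the $\alpha_j,\beta_j$. Put $w_0=\omega_0=1$. Let $B$ be the $\Fp$-algebra on these variables defined by
\begin{gather}
a_1=(1,z),\qquad a_2=\alpha_1=(1,t),\qquad z=(b_2'')^p,\label{E1}\\
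a_3=\sum_{j=1}^3z_j\alpha_j,\qquad b_3=\sum_{j=1}^3b''_{1,j}\beta_j+\sum_{1\leq i<j\leq3}z_iz_jH_{ij},\label{E2}\\
u_1=\sum_{i=0}^r\omega_iz_1^iz_2^{r-i},\qquad u_4=u_2u_3,\label{E3}\\
\sum_{i=1}^{d+5}b'_{1,i}u_i=0.\label{E4}
\end{gather}

\emph{The polynomials $g_i$.} Let $\delta$ bound the degrees of these equations, and let $\mu_0,\dots,\mu_e$ be all monomials of degree at most $\delta$ in the variables. Define elements of $B\otimes P$ by
\[
U_1=\sum_{i=0}^rw_iZ_1^iZ_2^{r-i},\quad U_2=\sum_{i=0}^e\mu_iZ_1^iZ_3^{e-i},\quad U_3=\sum_{i=0}^e\mu_iZ_2^iZ_3^{e-i},\quad U_4=U_2U_3.
\]
They are homogeneous in $Z$, of degrees $(e_1,e_2,e_3,e_4)=(r,e,e,2e)$. Write
\[
(U_1,\dots,U_4)=\sum_\rho\gamma_\rho\otimes\ell_\rho,\qquad\gamma_\rho\in B,\quad\ell_\rho\in\textstyle\bigoplus_iP_{e_i},
\]
with both families linearly independent over $\Fp$. Let $L$ be the $\Fp$-span of the $\ell_\rho$. Then $N=L+\bigoplus_i\fn^{e_i+1}$ is a submodule of $P^4$, and Lemma~\ref{lem:embed} provides $g_1,\dots,g_{d+5}$ and $J$. Since $L$ is carried into $\fn J$, there are $U_5,\dots,U_{d+5}\in B\otimes\fn$ with
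\begin{equation}\label{eq:U}
\sum_{i=1}^{d+5}g_iU_i=0.
\end{equation}

\emph{The ring $\Lambda$.} Choose a power $D$ of $p$ which exceeds every $e_i$ and every $\deg g_i$ and satisfies $\fn^{[D]}\subseteq J$. Put $Q=pD$. Let
\[
G(Z_0,Z)=\big(Z_0^Dg_1(Z/Z_0),\dots,Z_0^Dg_{d+5}(Z/Z_0),\ Z_1^D,\dots,Z_d^D\big),
\]
a tuple of $2d+5$ forms of degree $D$. Finally, let $\Lambda$ be the quotient of $B$ by the equations
\begin{equation}\label{E5}
b_j=G(a_j)\qquad(j=1,2,3).
\end{equation}
In $\Lambda$ we have $b'_{1,i}=g_i(z)$, $b_1''=z^D$ and $z=t^Q$. We regard $\Lambda$ as a $P$-algebra by $Z\mapsto z$.

\begin{thm}\label{thm:descent}
Let $V$ be a module of finite length over a commutative ring $C$, with a $C$-linear action of $\Lambda$. If $V$ is a free $P/\fn^{[Q]}$-module, then $V=0$.
\end{thm}

\begin{proof}
Put $\overline V=V/\fn V$ and $\mathcal E=\operatorname{End}_C(\overline V)$, and use bars for the operators induced on $\overline V$. We construct a new $C$-linear action of $\Lambda$ on $\overline V$ for which $\overline V$ is free over $P/\fn^{[Q]}$. If $V\neq0$, then $\overline V$ is nonzero and has smaller length, so the theorem follows by induction.

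For $j<Q$, freeness gives $\fn^jV/\fn^{j+1}V=\overline V\otimes P_j$. Hence an element $f\in\Lambda$ with $fV\subseteq\fn^jV$ has a leading form $\ini_j(f)\in\mathcal E\otimes P_j$. Leading forms are multiplicative as long as the total degree is less than $Q$.

\emph{Step 1: a linear map $B\to\mathcal E$.} Tensoring the injection $P^4/N\to P/J$ with the free $P/\fn^{[Q]}$-module $V$ gives an injection $V^4/NV\to V/JV$. By \eqref{E4}, it follows that $(u_1v,\dots,u_4v)\in NV$ for all $v\in V$. Thus $u_iV\subseteq\fn^{e_i}V$ for $i\leq4$, and
\[
\big(\ini_{e_i}(u_i)\big)_{i\leq4}=\sum_\rho\theta_\rho\otimes\ell_\rho
\]
for some $\theta_\rho\in\mathcal E$. Choose an $\Fp$-linear map $\lambda\colon B\to\mathcal E$ with $\lambda(\gamma_\rho)=\theta_\rho$. Then $\ini_{e_i}(u_i)=(\lambda\otimes1)(U_i)$ for $i\leq4$.

\emph{Step 2: an action of $B$.} Take leading forms in the two equations \eqref{E3} and compare coefficients. The monomials $Z_1^iZ_2^jZ_3^{2e-i-j}$ are distinct, so we obtain
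\begin{equation}\label{eq:lambda}
\lambda(w_i)=\overline\omega_i,\qquad\lambda(\mu_i\mu_j)=\lambda(\mu_i)\lambda(\mu_j).
\end{equation}
In particular $\lambda(1)=1$, and the values of $\lambda$ on the variables commute. The homomorphism from the polynomial ring to $\mathcal E$ with these values agrees with $\lambda$ on monomials of degree at most $\delta$. It therefore kills the equations \eqref{E1}--\eqref{E4}, and defines an action of $B$ on $\overline V$. By \eqref{eq:lambda}, the tuples $a_j$ and $b_j$ now act as $\overline\alpha_j$ and $\overline\beta_j$.

\emph{Step 3: the action factors through $\Lambda$.} By \eqref{E2} and \eqref{E5}, the original action satisfies
\[
G(z_1\alpha_1+z_2\alpha_2+z_3\alpha_3)=\sum_jz_j^D\beta_j+\sum_{i<j}z_iz_jH_{ij}.
\]
Fix $j\leq3$ and pass to $V/(z_i:i\neq j)V$. There $z_j^D(G(\alpha_j)-\beta_j)=0$. This quotient is free over $\Fp[Z_j]/(Z_j^Q)$ and $D<Q$, so $G(\overline\alpha_j)=\overline\beta_j$. This is \eqref{E5} for the new action.

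\emph{Step 4: freeness.} Since $a_1=(1,z)$ now acts as $\overline\alpha_1=(1,\overline t)$, the new action of $z$ is $\overline t$. On $V$ we have $z=t^Q$. By Lemma~\ref{lem:free}(b), $V$ is free over $\Fp[t]/(t^{Q^2})$. Hence $\overline V$ is free over $\Fp[t]/(t^Q)$, as required.
\end{proof}

\subsection{Solving the system}
We must still solve the equations in a ring where $z$ is a system of parameters. For this we ask that the new solution found above be the $Q$th root of the old one. The resulting system has one equation too many, but it also has one syzygy.

\begin{prp}\label{prp:syz}
Put $n=2d+4$ and $m=Q^3$. There are polynomials $f_0,\dots,f_n$ and $c_0,\dots,c_n$ in $\mathbb Z_p[y_1,\dots,y_d,x_1,\dots,x_n]$ and an integer $l$ with the following properties.
\begin{enumerate}
\item We have $f_0\in(y)$, and $f_i-x_i^Q\in(y)$ for $i\geq1$.
\item We have $\sum c_if_i\in(p)$ and $(y)^l\subseteq(c_0,\dots,c_n)$.
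\item Let $R$ be a local $\mathbb Z_p[y,x]$-algebra in which $y$ is a system of parameters. If $p$ and $f_0$ lie in $(y_1^m,\dots,y_d^m)R$, then $R$ has no small Cohen--Macaulay module.
\end{enumerate}
\end{prp}

\begin{proof}
We first work over $\Fp$. Let $x$ consist of the $d+1$ entries of $\alpha_3$ and the $d+3$ variables $u_i$ with $i\neq1,4$. Assign to the other variables of $B$ values in $\Fp[y,x]$ as follows. Put
\[
z=y^{Q^2},\qquad t=y^Q,\qquad\alpha_2=(1,y).
\]
Define $\alpha_1,a_1,a_2,a_3$ by \eqref{E1} and \eqref{E2}, and put $b_j=G(a_j)$ and $\beta_j=G(\alpha_j)$. As $G$ is homogeneous of degree $D$, expanding $G(a_3)$ yields $H_{ij}$ satisfying \eqref{E2}. Define $u_1,u_4$ by \eqref{E3}. All equations of $\Lambda$ now hold except \eqref{E4}. With $f_0=\sum g_i(z)u_i$ we obtain a map
\begin{equation}\label{eq:map}
\Lambda\longrightarrow\Fp[y,x]/(f_0).
\end{equation}
Let $\widehat u_i\in(y)$ represent the image of $U_i$ under this map and $Z\mapsto z^Q$. Let $f_1,\dots,f_n$ be the entries of $\alpha_3^Q-a_3$, followed by the polynomials $u_i^Q-\widehat u_i$ with $i\neq1,4$. These satisfy (a).

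Work modulo $f_0$ and the entries of $\alpha_3^Q-a_3$. Then $\alpha_j^Q=a_j$ for all three $j$. Since $G$ has coefficients in $\Fp$, also $\beta_j^Q=b_j$. So $\omega_i^Q=w_i$, and therefore $u_1^Q=\widehat u_1$. Subtracting the image of \eqref{eq:U} from $f_0^Q$ gives
\[
\sum_{i=2}^{d+5}g_i(z)^Q\,(u_i^Q-\widehat u_i)=0.
\]
Here $u_4^Q-\widehat u_4=u_2^Qu_3^Q-\widehat u_2\widehat u_3$ is a combination of $u_2^Q-\widehat u_2$ and $u_3^Q-\widehat u_3$. We have thus found a relation $\sum c_if_i=0$ in $\Fp[y,x]$ whose coefficients include $g_5(z)^Q,\dots,g_{d+5}(z)^Q$. These are forms in $y$ which generate an ideal containing some $(y)^l$.

Lift all polynomials to $\mathbb Z_p$, preserving (a) and lifting these last coefficients to forms in $y$. Nakayama's lemma, applied to the forms of degree $l$, gives (b).

For (c), suppose $M$ is a small Cohen--Macaulay module. Then $V=M/(y_1^m,\dots,y_d^m)M$ is nonzero and of finite length. It is a $\Lambda$-module by \eqref{eq:map}, and it is free over $P/\fn^{[Q]}$ by Lemma~\ref{lem:free}(a). This contradicts Theorem~\ref{thm:descent}.
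\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $O=W[\pi]$ with $\pi^{l+m}=p$. Substitute $y_1=\pi$, so that the $f_i$ and $c_i$ lie in $\mathcal P=O[y_2,\dots,y_d,x]$. By Proposition~\ref{prp:syz}(b) we have $p\in\pi^m(c_0,\dots,c_n)$. After changing each $f_i$ by a multiple of $\pi^m$, we may therefore assume that
\[
\sum c_if_i=0\quad\text{in }\mathcal P.
\]
On $\mathcal U=\Spec\mathcal P\smallsetminus V(y)$ the row $(c_i)$ is unimodular. Its kernel $\mathcal K$ is a vector bundle of rank $n$, and $f=(f_i)$ is a section of $\mathcal K$.

Let $s_1,s_2,\dots$ be the finitely many sections $y_i^m\xi\kappa$, where $\xi\in\{1,y_2,\dots,y_d,x_1,\dots,x_n\}$ and $\kappa$ is a Koszul syzygy of $(c_i)$. The sections $y_i^m\kappa$ generate $\mathcal K$. So on each of the two fibers of $\mathcal U$ over $O$, the $s_j$ span the $1$-jets of $\mathcal K$ at every geometric point. The fibers have dimension $n+d-1$, while the jets with value zero and derivative of rank less than $n$ have codimension $n+d$. Hence, on each fiber,
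\[
f'=f+\sum\gamma_js_j
\]
is transverse to the zero section for general coefficients $\gamma_j$. The field $k$ is infinite, and each residue class of tuples over $O$ is Zariski dense over $O[1/p]$. We can therefore choose $\gamma_j\in O$ which work on both fibers. The zero scheme of $f'$ in $\mathcal U$ is then smooth over $O$.

Let $R_0=O[[y_2,\dots,y_d,x]]/(f'_0,\dots,f'_n)$. By Proposition~\ref{prp:syz}(a), it is nonzero and finite over $O[[y_2,\dots,y_d]]$. Its punctured spectrum thus lies over $\mathcal U$, and is regular because $\mathcal P$ is excellent. The ambient power series ring has dimension $d+n$, so every component of $R_0$ has dimension at least $d-1>0$. Its generic point therefore lies over $\mathcal U$, where $(f')$ is locally generated by $n$ elements. It follows that every component has dimension $d$.

Let $R$ be the normalization of one component. It is a complete normal local domain, and a finite extension of $O[[y_2,\dots,y_d]]$, with residue field $k$ and regular punctured spectrum. Neither modification changed $f_0$ modulo $(y_1^m,\dots,y_d^m)$, and this ideal contains $p$. By Proposition~\ref{prp:syz}(c), $R$ has no small Cohen--Macaulay module.
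\end{proof}

\section{Examples}\label{sec:examples}

A small Cohen--Macaulay module over a module-finite extension domain restricts to one over the base. So their absence passes to all such extensions.

\begin{xmp}[A counterexample which is \'etale in characteristic zero]
Apply Theorem~\ref{thm:C} to a three-dimensional ring from Theorem~\ref{thm:B}, and normalize. We obtain a finite normal extension domain of $W[[x_2,x_3]]$ which is \'etale away from $p$ and has no small Cohen--Macaulay module. Almost purity applies directly to this ring, and gives it a lim Cohen--Macaulay sequence.
\end{xmp}

\begin{xmp}[Counterexamples over any base]
Let $R_1$ be any complete local domain of mixed characteristic and dimension $d\geq3$. Enlarge it by adjoining $\pi=p^{1/(l+m)}$, and extend $y_1=\pi$ to a system of parameters $y$. Take the polynomials $f_i$ with $\sum c_if_i=0$ from the proof of Theorem~\ref{thm:B}. The same dimension count shows that the quotient of $R_1[[x]]$ by a minimal prime of $(f)$ is a module-finite extension domain of $R_1$. By Proposition~\ref{prp:syz}(c), it has no small Cohen--Macaulay module.
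\end{xmp}

\begin{xmp}[An $F$-Buchsbaum domain with no small Cohen--Macaulay module]
The proof of Theorem~\ref{thm:B} also applies with $O=k[[\pi]]$. Let $S$ be the resulting isolated singularity of characteristic $p$. Its test ideal $\tau$ is $\fm_S$-primary, and $\tau I^*=\tau I$ for every ideal $I$ because $S$ is complete and reduced \cite{Vra02}.

Put $R=k+\tau$. This is a complete local domain with maximal ideal $\fm=\tau$, over which $S$ is finite. For a parameter ideal $\fq\subseteq R$ we have
\[
\fm\fq^*\subseteq\tau(\fq S)^*=\tau\fq\subseteq\fq.
\]
So $R$ is tight Buchsbaum by \cite[Theorem 5.1]{MQ22}, and hence $F$-Buchsbaum by \cite[Proposition 3.10]{GMMQS}. An $R$-module $M$ of depth at least two satisfies $M\cong\operatorname{Hom}_R(\tau,M)$, and is therefore an $S$-module. Thus $R$ has no small Cohen--Macaulay module.

No such ring is $F$-injective, by a standard argument (compare \cite{Sch14}). Since $k$ is perfect, $F$-injectivity would make Frobenius bijective on the finite length modules $H^i_\fm(R)$ for $i<d$, and injective on $H^d_\fm(R)$. Then $F_*R/R$ would have depth $d$.
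\end{xmp}

Theorem~\ref{thm:A} does not cover every ring of dimension three, since the generic fiber of a normal threefold can have isolated singular points. We do not know the answer to the following.

\begin{qst}
Does a complete local domain of mixed characteristic with perfect residue field have a lim Cohen--Macaulay sequence whenever $R[1/p]$ is Cohen--Macaulay?
\end{qst}

\end{document}
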